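\documentclass{amsart}

\usepackage[a4paper,hmargin=3.2cm,vmargin=3.6cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Sg}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\h}{\mathcal{H}}
\newcommand{\s}{\mathcal{S}}
\newcommand{\be}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
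\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{The isoperimetric problem in the sub-Riemannian spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isoperimetric problem in the sub-Riemannian sphere $\sph^{2n+1}$ for every $n\geq1$. Among measurable sets of given volume, the horizontal perimeter is minimized by the balls enclosed by Pansu spheres and by no other set. For $n=1$ this is the spherical Pansu conjecture of Hurtado and Rosales. The inequality is a special case of a sharp L\'evy--Gromov inequality for compact Sasakian manifolds with $\Ric\geq 2n$, where equality occurs only in the sphere. The same results hold for the Riemannian metrics obtained by lengthening the Reeb orbits, which settles the isoperimetric problem in the Berger spheres with long fibers. The proofs rest on a second variation estimate and a maximum principle for the isoperimetric profile.
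\end{abstract}

\maketitle

\section{Introduction}

Very few sub-Riemannian manifolds have a known isoperimetric profile. A basic obstacle is that the horizontal perimeter is a degenerate functional, so that its minimizers cannot be assumed to be smooth. In this paper we determine the profile and all the minimizers in the spheres $\sph^{2n+1}$, endowed with the distribution orthogonal to the Hopf fibers. We also show that these spaces are extremal among the Sasakian manifolds with the same lower bound on the Ricci curvature.

Pansu \cite{pansu} conjectured that the isoperimetric regions of the first Heisenberg group are bounded by certain spheres of revolution. Recent preprints of Chen, Kao and Lien \cite{ckl1,ckl2} prove this in all the Heisenberg groups, and Espinar and Mira \cite{em} have solved the Riemannian problem in $\mathrm{Nil}_3$. In $\sph^3$, Hurtado and Rosales \cite{hr1} found the analogous spheres $\s_\la$ and conjectured that they bound the isoperimetric regions \cite[Sect.~6]{hr2}. They proved it for minimizers of class $C^2$ \cite{hr4}, and among the $C^1$ sets that lie in a vertical solid tube and contain a horizontal section of it \cite[Thm.~5.1]{hr5}. Other isoperimetric inequalities follow from Santal\'o formulas \cite{cy,prs}. As far as we know, these were the strongest results available in the sphere.

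Theorem~\ref{th:main} below proves the conjecture, with its uniqueness statement, in every dimension and with no hypothesis on the competitors. In $\sph^3$ it says that, for any $\la\in\rr$,
\[
\text{volume}=\pi^2\Big(1-\frac{\la\,(2\la^2+3)}{2\,(1+\la^2)^{3/2}}\Big)
\quad\Longrightarrow\quad
\text{horizontal perimeter}\geq\frac{\pi^2}{(1+\la^2)^{3/2}},
\]
with equality only for the regions bounded by a congruent copy of $\s_{|\la|}$. As an application, Corollary~\ref{cor:plateau} gives uniqueness for the Plateau problem of \cite[Thm.~4.1]{hr5} in the class $C^1$, a case left open there.

The inequality comes from a comparison result, Theorem~\ref{th:lg}. If a compact Sasakian manifold has $\Ric\geq 2n$, then its normalized horizontal profile lies above that of $\sph^{2n+1}$, and the two profiles can touch at an intermediate volume only if the manifold is the sphere. Both theorems are proved for a family of perimeters $P_\eps$, $0\leq\eps\leq 1$, joining the horizontal perimeter to the Riemannian one. At $\eps=1$ we recover the L\'evy--Gromov inequality for these manifolds. For $0<\eps<1$ we obtain the isoperimetric regions of the Berger spheres whose fibers are longer than in the round metric. When $n=1$ this confirms an expectation of Torralbo and Urbano \cite{tu}.

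Several ingredients come from earlier work. The deduction of isoperimetric comparisons from a differential inequality for the profile goes back to Bavard and Pansu \cite{bp}; see also \cite{bayle,nw}. Our test function $1+x\arctan x$ was used on rotational spheres by Torralbo and Urbano \cite{tu}, and on general surfaces in \cite{em} and \cite{ckl1}. The cancellation between its second variation and the second derivative of the profile appears, for the first Heisenberg group, in \cite{ckl1}. Our treatment of equality for $\eps=0$ follows the scheme of \cite{ckl1,ckl2}: approximate a minimizer by penalized Riemannian minimizers, assign a center to each boundary point, and use stability to make the centers concentrate. No theorem of \cite{ckl1,ckl2,em} is used here.

Those three papers rely on the Heisenberg dilations, which have no counterpart in our setting. We replace them with an estimate valid in any dimension and for any $\eps\in(0,1]$, Proposition~\ref{prop:key}. It shows that the profile, as a function of the volume and of $\eps$, is a supersolution of a nonlinear parabolic equation which the model spheres solve exactly. Since the total volume is finite, the maximum principle then gives the sharp inequality.

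Section~\ref{sec:prelim} collects background material, and Section~\ref{sec:estimate} contains the second variation estimate. The model spheres are studied in Section~\ref{sec:spheres}. We prove the comparison theorem in Section~\ref{sec:lg} and characterize the minimizers in Section~\ref{sec:unique}.

\section{Preliminaries}
\label{sec:prelim}

In this section we fix the notation and state the standard facts that will be needed.

\subsection{Sasakian manifolds}

Throughout the paper $(M,g)$ is a compact connected Sasakian manifold without boundary, of dimension $2n+1\geq3$, with $\Ric\geq 2n\,g$. Thus, there is a unit Killing field $T$ such that, if $D$ is the Levi-Civita connection, $\eta:=g(T,\cdot)$ and $JX:=D_XT$, then
\[
J^2X=-X+\eta(X)\,T,\qquad (D_XJ)Y=\eta(Y)\,X-g(X,Y)\,T.
\]
The \emph{horizontal distribution} is $\h:=\ker\eta$, and $X_h$ denotes the horizontal part of $X$. The model is the unit sphere $\sph:=\sph^{2n+1}\subset\cc^{n+1}$, where $T(p)=ip$ and $JX=iX_h$. We write $(\cdot\,,\cdot)$ for the Hermitian product of $\cc^{n+1}$, which is linear in the first variable.

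For $\eps\in(0,1]$ we set
\[
\tau:=1/\eps,\qquad b:=\tau^2-1,\qquad g_\eps=\ip{\cdot\,,\cdot}:=g+b\,\eta\otimes\eta,\qquad \xi:=\eps\,T.
\]
On $\sph$ these are the \emph{Berger metrics}. The connection $\nabla$ of $g_\eps$ is given by
\begin{equation}
\label{eq:conn}
\nabla_XY=D_XY+b\,\big(\eta(X)\,JY+\eta(Y)\,JX\big),
\end{equation}
and therefore
\begin{equation}
\label{eq:sas}
\nabla_X\xi=\tau JX,\qquad(\nabla_XJ)Y=\tau\,\big(\ip{\xi,Y}\,X-\ip{X,Y}\,\xi\big).
\end{equation}
Its Ricci tensor satisfies $\Ric_\eps(\xi,\cdot)=2n\tau^2\ip{\xi,\cdot}$, and $\Ric_\eps=\Ric-2b\,g$ on $\h$, see \cite[Ch.~7]{bg}. Hence, for any $g_\eps$-unit vector $N$,
\begin{equation}
\label{eq:ric}
\Ric_\eps(N,N)\geq 2n\tau^2-(2n+2)\,b\,\big(1-\ip{N,\xi}^2\big),
\end{equation}
with equality when $M=\sph$.

\subsection{Volume and perimeters}

Let $|M|$ be the volume of $(M,g)$, and $dv$ the Riemannian measure \emph{divided by} $|M|$. Sets are measurable and are identified when they differ by a null set. We put $V(E):=\int_Edv$ and, for $\eps\in[0,1]$,
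\[
P_\eps(E):=\sup\Big\{\int_E\divv_M(X+\eps\phi\,T)\,dv\,;\ X\text{ horizontal},\ g(X,X)+\phi^2\leq1\Big\},
\]
where $X$ and $\phi$ are smooth. Then $|M|\,P_0$ is the \emph{horizontal perimeter}. For $\eps>0$, $P_\eps$ is the perimeter in $(M,g_\eps)$ divided by the volume of $(M,g_\eps)$. We will use the following properties, see \cite{gn,agm}:
\begin{itemize}
\item[(P1)] $P_\eps(E)$ is nondecreasing in $\eps$, and lower semicontinuous in $(E,\eps)$ for the $L^1$ convergence of sets;
\item[(P2)] a family of sets with $P_0$ bounded is precompact in $L^1$;
\item[(P3)] if $P_0(E)<\infty$, there are smooth sets $E_j\to E$ with $P_0(E_j)\to P_0(E)$, and each of them satisfies $P_\eps(E_j)\to P_0(E_j)$ as $\eps\to0$.
\end{itemize}
By (P1) and (P2), the \emph{profile} $I_M(v,\eps):=\min\{P_\eps(E)\,;\,V(E)=v\}$ is well defined and lower semicontinuous on $[0,1]^2$.

\subsection{Minimizers and stability}

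Let $\eps>0$, and let $\Sg$ be a smooth hypersurface of $(M,g_\eps)$ with unit normal $N$ and shape operator $AX:=\nabla_XN$. For a boundary, $N$ is the outer normal. Gradients, divergences and Laplacians are taken in $\Sg$. An integral with no further indication is over $\Sg$ with respect to $\mu$, the area measure divided by the volume of $(M,g_\eps)$. Given $\psi\in C^\infty(M)$ we write
\[
q:=|A|^2+\Ric_\eps(N,N)-N(\psi),\quad L:=\Delta+q,\quad Q(u,w):=\int\big(\ip{\nabla u,\nabla w}-q\,uw\big),
\]
and $Q(u):=Q(u,u)$. If $\tr A+\psi$ is constant, any Killing field $K$ satisfies
\begin{equation}
\label{eq:killing}
L\ip{K,N}=-K(\psi).
\end{equation}
A smooth function on $\Sg$ is \emph{admissible} if it is bounded and its gradient is in $L^2$.

\begin{proposition}
\label{prop:reg}
Let $f$ be a smooth function on an open subinterval of $(0,1)$. Suppose that $E$ minimizes $P_\eps(E)-f(V(E))+\int_E\psi\,dv$ among the sets with volume in that interval. Then $\partial E$ is the disjoint union of a smooth hypersurface $\Sg$, with $\mu(\Sg)=P_\eps(E)$, and a compact set of Hausdorff dimension at most $2n-7$. Moreover:
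\begin{itemize}
\item[(i)] $\tr A=f'(V(E))-\psi$ and $|A|\in L^2$;
\item[(ii)] $\int\divv X=0$ for any smooth tangent field with $|X|\in L^2$ and $\divv X\in L^1$;
\item[(iii)] $Q(u)\geq f''(V(E))\,(\int u)^2$ for any admissible function $u$.
\end{itemize}
\end{proposition}

\begin{proof}
The set $E$ minimizes the Riemannian perimeter in small balls up to a multiple of the volume of the symmetric difference. The regularity theory for such sets \cite{morgan,simmons} gives the description of $\partial E$, and a bound $Cr^{2n}$ for its area in balls of radius $r$. As in \cite{sz,mr}, these two facts provide compactly supported Lipschitz functions $\zeta_j:\Sg\to[0,1]$ with $\zeta_j\to1$ pointwise and $\int|\nabla\zeta_j|^2\to0$. The variation formulas give the value of $\tr A$, and (iii) for compactly supported $u$. Taking $u=\zeta_j$, Fatou's lemma shows that $|A|\in L^2$. Now (ii) and (iii) follow by considering $\zeta_jX$ and $\zeta_ju$.
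\end{proof}

In this situation, admissible functions satisfy
\begin{equation}
\label{eq:product}
Q(u\chi)=\int u^2|\nabla\chi|^2+Q(u,u\chi^2),\qquad Q(u,w)=-\int w\,Lu\quad\text{if }Lu\in L^1.
\end{equation}

\section{A second variation estimate}
\label{sec:estimate}

Here we test the stability inequality with a function of the vertical component of the normal. Fix $\eps\in(0,1]$ and $\la\in\rr$, and define
\[
k:=\sqrt{1+\la^2},\qquad R:=\la^2+\tau^2,\qquad\delta:=\frac bR=\frac{1-\eps^2}{1+\eps^2\la^2},\qquad\beta:=\frac{\sqrt b}{k}.
\]
Note that $(1-\delta)R=k^2$, $\beta^2=\delta/(1-\delta)$ and $k\beta\leq\tau$. On an oriented hypersurface $\Sg$ we set
\begin{gather*}
s:=\ip{N,\xi},\qquad\rho:=1-\delta\,(1-s^2)=(1-\delta)(1+\beta^2s^2),\\
U:=\xi-sN,\qquad W:=JN,\qquad Y:=\la U-\tau W,\qquad Z:=\tau U+\la W.
\end{gather*}
The fields $U$ and $W$ are tangent and orthogonal, with $|U|^2=|W|^2=1-s^2$. So $Y\perp Z$ and $|Y|^2=R\,(1-s^2)$. By \eqref{eq:sas},
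\begin{equation}
\label{eq:basic}
\nabla s=AU-\tau W,\qquad\divv U=-s\tr A,\qquad\divv W=2n\tau s.
\end{equation}
We will compare $A$ with the operator
\[
A_0X:=\la X+\delta\,\big(\ip{X,W}\,Z-\ip{X,U}\,Y\big),\qquad B:=A-A_0.
\]
It is symmetric, with $\tr A_0=2n\la$ and $|A_0|^2=2n\la^2+2R\,(1-\rho)^2$. Since $A_0U=\la U-(1-\rho)\,Y$, we have
\begin{equation}
\label{eq:grads}
\nabla s=BU+\rho\,Y.
\end{equation}

The test function is
\[
F:=1+s\,G,\qquad G:=\beta\arctan(\beta s).
\]
Denoting by primes the derivatives with respect to $s$, one checks that
\begin{equation}
\label{eq:F}
G'=\frac\delta\rho,\qquad F-sF'=\frac{1-\delta}\rho,\qquad F''=\frac{2\delta\,(1-\delta)}{\rho^2},
\end{equation}
and also that
\begin{equation}
\label{eq:Fsize}
\sqrt{1+\beta^2s^2}\leq F\leq2\sqrt{1+\beta^2s^2},\qquad|G|\leq2\tau,\qquad|F'|\leq3\tau.
\end{equation}

\begin{lemma}
\label{lem:identities}
Suppose that $\tr A=2n\la-\psi$. Let $r+2\la\psi+N(\psi)\geq0$ be the difference between the two sides of \eqref{eq:ric}, and put
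\[
t:=\ip{BU,U}+\ip{BW,W},\qquad\cE:=\frac{|B|^2+2\delta\la t+r}{\rho}+\frac{2\delta\,|BU|^2}{\rho^2}.
\]
Then
\begin{align}
LF&=2nk^2+(1-\delta)\,\cE-F'\xi(\psi),\label{eq:LF}\\
\divv(GY)&=\frac\delta\rho\,\ip{BU,Y}+R\,(1-\rho)-(2nR-\la\psi)(F-1),\label{eq:div1}\\
\divv\Big(\frac G\rho\,BU\Big)&=\frac\delta\rho\,\ip{BU,Y}+\frac{\delta\,|BU|^2}{\rho^2}-(F-1)(\cE+\la\psi)-\frac G\rho\,\xi(\psi).\label{eq:div2}
\end{align}
Moreover, the field $\Xi:=(2n-2+\rho)\,Z-BW-\psi W$ is divergence free, and
\begin{equation}
\label{eq:div3}
\ip{\Xi,\nabla s}=\ip{(2n-2)\,Z-\psi W,\nabla s}+\tau\rho\,t-\ip{BU,BW}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\tr B=-\psi$ and $\ip{BW,Z}+\ip{BU,Y}=\la t$. Hence $\tr(A_0B)=-\la\psi+\delta\la t-2\delta\ip{BU,Y}$. Together with \eqref{eq:ric} and $b\,(1-s^2)=R\,(1-\rho)$, this gives
\[
q=2R\rho\,(n-1+\rho)+|B|^2+2\delta\la t-4\delta\ip{BU,Y}+r.
\]
By \eqref{eq:grads}, $2\delta|\nabla s|^2=2\delta|BU|^2+4\delta\rho\ip{BU,Y}+2R\rho^2(1-\rho)$. Therefore
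\begin{equation}
\label{eq:combination}
\frac q\rho+\frac{2\delta\,|\nabla s|^2}{\rho^2}=2nR+\cE.
\end{equation}
Since $LF=F''|\nabla s|^2+q\,(F-sF')+F'Ls$ and $Ls=-\xi(\psi)$, we obtain \eqref{eq:LF} from \eqref{eq:F}.

By \eqref{eq:basic}, $\divv Y=-(2nR-\la\psi)\,s$, and \eqref{eq:div1} follows. Next, $BU/\rho=\nabla s/\rho-Y$ and $\rho'=2\delta s$, so \eqref{eq:combination} yields
\[
\divv(BU/\rho)=-s\,(\cE+\la\psi)-\xi(\psi)/\rho.
\]
This implies \eqref{eq:div2}.

Finally, let $\varphi X:=JX+\ip{X,W}N$ be the tangential part of $JX$. From \eqref{eq:sas}, its covariant derivative in $\Sg$ is
\[
(\nabla^\Sg_e\varphi)X=\tau\,\big(\ip{U,X}\,e-\ip{e,X}\,U\big)-\ip{Ae,X}\,W+\ip{X,W}\,Ae.
\]
Tracing in $e$, the divergence of $\varphi$ is $(2n-1)\tau U-AW+(\tr A)\,W$. This equals $\Xi$, because $A_0W=\la W+(1-\rho)Z$. As $\varphi$ is skew-symmetric, $\divv\Xi=0$. Equation \eqref{eq:div3} follows from \eqref{eq:grads} and $\ip{Z,BU}-\ip{BW,Y}=\tau t$.
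\end{proof}

We define $\cM:=\int\big(2n+\delta\,(1-s^2)\big)$ and $\cD:=\cD_1+\cD_2$, where
\[
\cD_1:=\int\frac{|B|^2}{1+\beta^2s^2},\qquad\cD_2:=\int\frac{\beta^2\,|BU|^2}{(1+\beta^2s^2)^2}.
\]

\begin{proposition}
\label{prop:key}
Let $E$ be as in Proposition~\ref{prop:reg}. Take $2n\la:=f'(V(E))$, and let $\sigma$ be the $C^1$ norm of $\psi$ in $(M,g)$. Then
\begin{gather}
\frac{\cD}2\leq\Big(-f''(V(E))-\frac{4n^2k^2-C\sigma}{\cM}\Big)\Big(\int F\Big)^2,\label{eq:key}\\
(2n-C\sigma)\int F\leq\cM+\sqrt{\cM\cD},\label{eq:intF}
\end{gather}
where $C$ depends only on $n$ and on an upper bound for $|\la|$.
\end{proposition}

\begin{proof}
All the integrations by parts below are justified by Proposition~\ref{prop:reg}. We denote by $\mathcal O$ any quantity with $|\mathcal O|\leq C\sigma\int F$. Observe that $|\xi(\psi)|\leq\sigma/\tau$, $r\geq-C\sigma$ and $\rho\geq1-\delta$. Let
\[
y:=\frac\delta R\int\frac{\ip{BU,Y}}\rho.
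\]
We integrate \eqref{eq:div1} divided by $R$, and \eqref{eq:div2} multiplied by $1-\delta$. By \eqref{eq:Fsize} we get
\begin{equation}
\label{eq:two}
2n\int F=\cM+y+\mathcal O,\qquad(1-\delta)\int(F-1)\,\cE=k^2y+\cD_2+\mathcal O.
\end{equation}
Hence \eqref{eq:LF} gives
\begin{equation}
\label{eq:QF}
-Q(F)=k^2(\cM+2y)+\cD_2+(1-\delta)\int\cE+\mathcal O.
\end{equation}

To control the term of $\cE$ containing $t$, let $\Phi$ be the primitive of $\rho^{-2}$ in the variable $s$ with $\Phi(0)=0$. We have $\int\ip{\Xi,\nabla\Phi}=0$ and $\divv Z=\tau s\psi$. Thus \eqref{eq:div3} and \eqref{eq:basic} yield
\[
\tau\int\frac t\rho=\int\frac{\ip{BU,BW}}{\rho^2}-\int\Phi\,\big(W(\psi)+2\tau s\psi\big).
\]
Since $\delta(1-\delta)|\Phi|\leq\beta\leq\tau$ and $\beta|s|\leq F$, the last integral times $2\la\delta(1-\delta)/\tau$ is $\mathcal O$. On the other hand, as $\delta\la^2/\rho\leq\beta^2\la^2\leq\tau^2$,
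\[
\frac{2\delta}{\rho^2}\Big(|BU|^2+\frac\la\tau\ip{BU,BW}\Big)\geq-\frac{\delta\la^2}{2\tau^2\rho^2}\,|BW|^2\geq-\frac{|B|^2}{2\rho}.
\]
It follows that $(1-\delta)\int\cE\geq\cD_1/2+\mathcal O$.

The Cauchy--Schwarz inequality gives
\[
k^2y^2\leq\cD_2\int\delta\,(1-s^2)\leq\cD_2\,\cM/3.
\]
With \eqref{eq:two}, this proves \eqref{eq:intF}. It also turns \eqref{eq:QF} into
\[
-Q(F)\geq\frac{k^2(\cM+y)^2}{\cM}+\frac\cD2+\mathcal O.
\]
Here $(\cM+y)^2\geq(4n^2-C\sigma)(\int F)^2$ by \eqref{eq:two}, and $|\mathcal O|\leq C\sigma(\int F)^2/\cM$ because $\cM\leq(2n+1)\int F$. We conclude by applying Proposition~\ref{prop:reg} (iii) to $F$.
\end{proof}

\section{Pansu spheres and the center map}
\label{sec:spheres}

In this section $M=\sph$. We describe the hypersurfaces with $B=0$ and their limits as $\eps\to0$, and we find the equation that relates their area and volume.

For $\eps\in[0,1]$ and $\la\in\rr$ let $\gamma:=\sqrt{1-\eps^2}/k$. For $|\alpha|\leq1/\eps$ we put
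\[
\ell(\alpha):=k\sqrt{1+\gamma^2\alpha^2},\qquad\Theta(\alpha):=\la\gamma\arctan(\gamma\alpha),\qquad z(\alpha):=\frac{\la+i\alpha}{\ell(\alpha)}\,e^{-i\Theta(\alpha)}.
\]
When $\eps=0$ we include the limits $z(\pm\infty)$. One computes
\begin{equation}
\label{eq:z}
1-|z|^2=\frac{1-\eps^2\alpha^2}{\ell^2},\qquad\frac{d|z|^2}{d\alpha}=\frac{2\,(1+\eps^2\la^2)\,\alpha}{\ell^4},\qquad\operatorname{Re}\Big(e^{i\Theta}\frac{dz}{d\alpha}\Big)=0.
\end{equation}
Moreover, $z(-\alpha)=\overline{z(\alpha)}$, and replacing $\la$ with $-\la$ changes $z$ into $-\overline z$. For $\la,\alpha>0$ the argument of $z$ lies in $(0,\pi/2)$, since $\la\gamma<1$. So $z$ traces a regular simple arc that cuts the closed unit disk into two parts. Given $c\in\sph$, let $\s^\eps_\la(c)$ be the set of $p\in\sph$ such that $(p,c)$ lies on the arc. Let $\be^\eps_\la(c)$ be the set of $p\in\sph$ such that $(p,c)$ lies in the part containing $1$.

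We call $\s^0_\la(c)$ the \emph{Pansu sphere} with center $c$. For $n=1$ and $\la\geq0$, the substitution $\alpha=-k\cot(kx)$ gives
\[
e^{i\pi(1-\la/k)/2}\,z=e^{-i\la x}\big(\cos(kx)+i\,(\la/k)\sin(kx)\big),\qquad0\leq x\leq\pi/k.
\]
This is the first complex coordinate of the geodesics that generate the sphere $\s_\la$ in \cite[Sect.~3]{hr5}. Hence $\s^0_\la(c)$ is congruent to $\s_\la$.

By a \emph{normal pair} we mean a point $p\in\sph$ together with a vector $\nn=\nu+\alpha\,ip$, where $\nu\in\h_p$ and $|\nu|^2+\eps^2\alpha^2=1$. We define its \emph{center} $c$ by
\begin{equation}
\label{eq:center}
\vv:=\la p-\nn,\qquad c:=e^{i\Theta(\alpha)}\,\vv/\ell(\alpha).
\end{equation}
Since $|\vv|=\ell(\alpha)$ and $(\vv,p)=\la-i\alpha$, we have $c\in\sph$ and $(p,c)=z(\alpha)$. On an oriented hypersurface we take for $\nn$ the appropriate positive multiple of the $g$-unit normal, omitting the points with horizontal tangent space if $\eps=0$. The flux of a vector field $X$ is then $\int g(X,\nn)\,d\mu$, where $\mu$ is the perimeter measure of $P_\eps$. For $\eps>0$ we have
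\[
\nu=N_h,\qquad\alpha=\tau s,\qquad\gamma\alpha=\beta s,\qquad\ell^2=R\rho,\qquad\nn=N^\sharp,
\]
where $X^\sharp:=X+b\,\eta(X)\,T$ is characterized by $g(X^\sharp,\cdot)=\ip{X,\cdot}$.

\begin{lemma}
\label{lem:center}
Let $\eps>0$. For any vector $X$ tangent to an oriented hypersurface,
\begin{align}
X(\vv)&=\eps\delta\,\ip{X,Y}\,(\alpha-i\la)\,\vv-(BX)^\sharp,\label{eq:dv}\\
X(c)&=-\frac{e^{i\Theta}}\ell\Big((BX)^\sharp+\frac{\eps\delta}\rho\,\ip{BU,X}\,(\alpha-i\la)\,\vv\Big).\label{eq:dc}
\end{align}
In particular, $c$ is locally constant if and only if $B=0$.
\end{lemma}

\begin{proof}
We differentiate $g(\nn,\cdot)=\ip{N,\cdot}$ using \eqref{eq:conn}. As $g(X,\nn)=0$, the Euclidean derivative of $\nn$ is
\[
X(\nn)=D_X\nn=(AX)^\sharp-b\,\eta(X)\,W-b\,\ip{X,W}\,ip.
\]
Now insert $A=A_0+B$, $\eta(X)=\eps\ip{X,U}$ and $b=\delta R$ to get
\[
X(\vv)+(BX)^\sharp=-\eps\delta\,\ip{X,Y}\,\big(R\,ip-\tau U^\sharp-\la W\big).
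\]
Since $U^\sharp=\tau ip-s\nn$ and $W=i\nn+\alpha p$, the last factor is $(i\la-\alpha)\vv$. This proves \eqref{eq:dv}. The logarithmic derivative of $e^{i\Theta}/\ell$ with respect to $s$ is $-\eps\delta(\alpha-i\la)/\rho$, so \eqref{eq:dc} follows from \eqref{eq:grads}. Finally, the real scalar product of $ip$ with the expression in large parentheses is
\[
\Big(\tau-\frac{\eps\delta\,(\la^2+\alpha^2)}\rho\Big)\ip{BU,X}=\frac{\ip{BU,X}}{\tau\rho}.
\]
Thus $dc=0$ forces $BU=0$, and then $B=0$.
\end{proof}

For a function $f(v,\eps)$ we introduce the operators
\[
m[f]:=(2n+\delta)\,f-\delta\,\eps f_\eps,\qquad\cN[f]:=m[f]\,f_{vv}+f_v^2+4n^2,
\]
where $\delta=(1-\eps^2)/(1+\eps^2\la^2)$ is evaluated at $\la=f_v/(2n)$. For $\eps\in\{0,1\}$ we have $\delta\eps=0$, and $f$ is regarded as a function of $v$ alone.

\begin{proposition}
\label{prop:spheres}
The following statements hold for $\eps\in[0,1]$.
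\begin{itemize}
\item[(i)] The normal pairs with center $c$ are exactly the outer normal pairs of $\s^\eps_\la(c)$. Those with a given value of $\alpha$ form one orbit of the stabilizer of $c$ in $\mathrm U(n+1)$. If $\eps>0$, then $\s^\eps_\la(c)$ is a smooth embedded sphere with $B=0$.
\item[(ii)] The image under $\alpha$ of the perimeter measure of $\be^\eps_\la(c)$ is
\[
\frac n\pi\,(1+\eps^2\la^2)\,(1-\eps^2\alpha^2)^{n-1}\,\ell(\alpha)^{-2n-2}\,d\alpha,\qquad|\alpha|<1/\eps.
\]
\item[(iii)] The map $\la\mapsto V(\be^\eps_\la(c))$ is a decreasing bijection from $\rr$ onto $(0,1)$. The function defined by
\[
I\big(V(\be^\eps_\la(c)),\eps\big):=P_\eps(\be^\eps_\la(c)),\qquad I(0,\eps)=I(1,\eps):=0,
\]
is continuous on $[0,1]^2$. It is smooth on $(0,1)^2$, and smooth in $v\in(0,1)$ for $\eps\in\{0,1\}$. It satisfies $I_v=2n\la$, $m[I]>0$ and $\cN[I]=0$.
\end{itemize}
\end{proposition}

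\begin{proof}
We may take $c=(1,0,\ldots,0)$. By \eqref{eq:center}, the normal pairs with center $c$ are
\[
p=\frac{e^{-i\Theta}}\ell\,(\la+i\alpha,\mathbf y),\qquad\nn=\la p-\ell\,e^{-i\Theta}c,\qquad\mathbf y\in\cc^n,\quad|\mathbf y|^2+\eps^2\alpha^2=1.
\]
The first formula is an embedding onto $\s^\eps_\la(c)$, except that two poles are missed when $\eps=0$. The vector $\nn$ is normal by the last identity in \eqref{eq:z}. It points outwards, since its first coordinate at $\alpha=0$ is $-1/k$. Now (i) follows from Lemma~\ref{lem:center}.

The map $p\mapsto(p,c)$ sends $dv$ to the measure on the disk with density $\frac n\pi(1-|z|^2)^{n-1}$, and sends $T$ to the rotation field. Comparing fluxes across the portion of $\s^\eps_\la(c)$ that lies over a subarc, we get
\[
|\alpha|\,d\mu=\frac n{2\pi}\,(1-|z|^2)^{n-1}\,\big|d|z|^2\big|.
\]
Then \eqref{eq:z} gives (ii). For $\eps=0$ the Riemannian area is proportional to $\int\sqrt{1+\alpha^2}\,d\mu<\infty$, so the poles do not affect the perimeter or the divergence theorem.

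Let $\mathcal A(\la,\eps)$ and $\mathcal V(\la,\eps)$ be the perimeter and the volume of $\be^\eps_\la(c)$. The density in (ii) is at most $n/(\pi\ell^2)$, and $\ell^2\geq\max\{1,\la^2+\alpha^2\}$. Hence $\mathcal A$ is continuous on $\rr\times[0,1]$ and $\mathcal A\leq n/|\la|$. The function $\mathcal V$ is also continuous, since the arcs vary continuously. For $\la>0$ the set $\be^\eps_\la(c)$ lies in $\{|(p,c)|\geq\la/k\}$, so that $\mathcal V(\la,\eps)=1-\mathcal V(-\la,\eps)\leq k^{-2n}$.

Let $\eps>0$. The mean curvature is $\tr A=2n\la$, so $\mathcal A_\la=2n\la\,\mathcal V_\la$, and the normal speed $u$ of the family $\la\mapsto\s^\eps_\la(c)$ satisfies $Lu=-2n$. By \eqref{eq:LF} and \eqref{eq:div1} we have $LF=2nk^2$ and $2n\int F=\cM$. Therefore
\begin{equation}
\label{eq:dV}
\mathcal V_\la=\int u=\frac1{2nk^2}\int F\,Lu=-\frac{\cM}{2nk^2}.
\end{equation}
Integrating in $\la$ and using dominated convergence, the formulas for $\mathcal A_\la$ and $\mathcal V_\la$ extend to $\eps=0$ with $\cM=(2n+1)\mathcal A$. This proves the bijectivity and the regularity claimed in (iii), and gives $I_v=2n\la$ and $I_{vv}=-4n^2k^2/\cM$.

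It remains to see that $\cM=m[I]$, which is clear for $\eps\in\{0,1\}$. If $0<\eps<1$, any set $E$ with $P_\eps(E)<\infty$ satisfies
\begin{equation}
\label{eq:deps}
P_{\eps'}(E)=\int\sqrt{1-s^2+(\eps'/\eps)^2s^2},\qquad\eps\,\partial_\eps P_\eps(E)=\int s^2.
\end{equation}
Differentiating the definition of $I$ with respect to $\eps$, we obtain $\eps I_\eps+2n\la\eps\,\mathcal V_\eps=\int s^2+2n\la\eps\,\mathcal V_\eps$. So $\eps I_\eps=\int s^2$, and $\cM=m[I]$.
\end{proof}

For $\eps=0$, statement (ii) and equation \eqref{eq:dV} give the explicit values
\[
P_0(\be^0_\la(c))=\frac{a_n}{(1+\la^2)^{n+1/2}},\qquad V(\be^0_\la(c))=\frac{(2n+1)\,a_n}{2n}\int_\la^\infty\frac{dx}{(1+x^2)^{n+3/2}},
\]
where $a_n:=n\,4^{-n}\binom{2n}n$. For $n=1$, multiplication by $|\sph^3|=2\pi^2$ yields the numbers in the introduction.

\section{The isoperimetric inequality in Sasakian manifolds}
\label{sec:lg}

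We now compare the profile of $M$ with the model function $I$. The link with Section~\ref{sec:estimate} is the following supersolution property.

\begin{lemma}
\label{lem:super}
Let $v\in(0,1)$, $\eps\in[0,1]$, and let $f$ be a smooth function such that $I_M-f$ has a local minimum at $(v,\eps)$. If $\eps\in\{0,1\}$, only the first variable is allowed to vary. If $I_M\leq f$ at $(v,\eps)$, then $\cN[f]\leq0$ at this point, with strict inequality when $I_M<f$.
\end{lemma}

\begin{proof}
It suffices to show that, at $(v,\eps)$,
\begin{equation}
\label{eq:super}
f_{vv}<0,\qquad-f_{vv}\,\big((2n+\delta)\,I_M-\delta\,\eps f_\eps\big)\geq f_v^2+4n^2.
\end{equation}
Let $\eps>0$, and take $E$ attaining $I_M(v,\eps)$. Then Proposition~\ref{prop:key} applies with $\psi=0$, and gives $-f_{vv}\,\cM\geq4n^2k^2=f_v^2+4n^2$. If $\eps<1$, the function $\eps'\mapsto P_{\eps'}(E)-f(v,\eps')$ has a local minimum at $\eps$, so $\eps f_\eps=\int s^2$ by \eqref{eq:deps}. Hence $\cM=(2n+\delta)I_M-\delta\eps f_\eps$, an identity that is trivial for $\eps=1$. This proves \eqref{eq:super}.

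Let $\eps=0$. After subtracting from $f$ the fourth power of the distance to $v$, we can suppose that the minimum is strict on a compact interval centered at $v$. For $\eps'>0$ let $E_{\eps'}$ minimize $P_{\eps'}-f\circ V$ among the sets with volume in this interval. By (P3), the upper limit of the minima as $\eps'\to0$ is at most $I_M(v,0)-f(v)$. Since $P_{\eps'}\geq P_0$ and $I_M$ is lower semicontinuous, we deduce that $V(E_{\eps'})\to v$ and $P_{\eps'}(E_{\eps'})\to I_M(v,0)$. We apply Proposition~\ref{prop:key} to $E_{\eps'}$, use that $\cM\leq(2n+1)P_{\eps'}(E_{\eps'})$, and pass to the limit.
\end{proof}

\begin{theorem}
\label{th:lg}
Let $(M^{2n+1},g)$ be a compact connected Sasakian manifold with $\Ric\geq2n\,g$. For any $\eps\in[0,1]$ and any measurable set $E\subseteq M$ we have
\[
P_\eps(E)\geq I(V(E),\eps).
\]
If equality holds for some $\eps$ and some $E$ with $0<V(E)<1$, then $M$ is isomorphic to $\sph^{2n+1}$ as a Sasakian manifold.
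\end{theorem}

\begin{proof}
The function $I_M-I$ is lower semicontinuous on $[0,1]^2$ and vanishes for $v\in\{0,1\}$. At a negative minimum, Lemma~\ref{lem:super} would give $\cN[I]<0$, contradicting Proposition~\ref{prop:spheres} (iii). This proves the inequality.

Suppose now that $I_M(v_0,\eps_0)=I(v_0,\eps_0)$ with $0<v_0<1$. By Bishop's theorem, $\theta:=|M|/|\sph|\leq1$, with equality only if $M$ is isometric to $\sph$. In that case $T$ is the restriction of a skew-symmetric orthogonal linear map, and so it is conjugate to the Hopf field. Thus, it is enough to exclude $\theta<1$.

Assume that $\theta<1$. We first show, by the localization argument of B\'erard and Meyer \cite{bm}, that $I_M(v,\eps_0)>I(v,\eps_0)$ for small $v>0$. Let $d:=2n+1$ if $\eps_0>0$, and $d:=2n+2$ if $\eps_0=0$. By Proposition~\ref{prop:spheres} (ii), the perimeter of $\be^{\eps_0}_\la(c)$ is asymptotic to a multiple of $\la^{1-d}$ as $\la\to\infty$. As $I_v=2n\la$, there is $a>0$ with $I(v,\eps_0)\sim a\,v^{1-1/d}$ as $v\to0$.

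Fix $\kappa>0$. The inequality already proved and the coarea formula show that, on $\sph$, the total variation associated to $P_{\eps_0}$ is at least $(a-\kappa)\|u\|_{d/(d-1)}$ for any function $u$ supported in a small ball. By Darboux's theorem, any $x\in M$ has a neighborhood that can be mapped into $\sph$ preserving the contact form, and hence $T$ and the Riemannian volume. Composing with a linear symplectic map in Darboux coordinates, we can make the differential at $x$ an isometry. So the same estimate holds in small balls of $M$ with the constant $(a-2\kappa)\,\theta^{-1/d}$, where the power of $\theta$ comes from the normalization of $dv$. We apply it to the functions $\zeta_i1_E$, for a finite smooth partition of unity $\{\zeta_i\}$, and add the results to get
\[
(a-2\kappa)\,\theta^{-1/d}\,V(E)^{1-1/d}\leq P_{\eps_0}(E)+C_\kappa V(E).
\]
For small $\kappa$ this proves the claim.

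Take $0<v_1<v_0<v_2<1$ with $I_M(v_1,\eps_0)>I(v_1,\eps_0)$. If $0<\eps_0<1$, let $\mathcal R:=[v_1,v_2]\times[\eps_0-h,\eps_0+h]$, with $h$ so small that $\mathcal R\subset(0,1)^2$ and $I_M-I$ has a positive lower bound on the side $v=v_1$. Otherwise, let $\mathcal R:=[v_1,v_2]\times\{\eps_0\}$ and $h:=1$. For $\Lambda,\kappa>0$ we define on $\mathcal R$
\[
f:=I+\kappa\,(e^{\Lambda\omega}-1),\qquad\omega:=v_0-v-(\eps-\eps_0)^2/h^2.
\]
Since $\cN[I]=0$, we have
\[
\cN[f]=\kappa\,\Big(e^{\Lambda\omega}\big(\Lambda^2m[I]+O(\Lambda)\big)-(2n+\delta)\,I_{vv}\Big)+O_\Lambda(\kappa^2).
\]
As $m[I]>0$ and $I_{vv}<0$, this is positive on $\mathcal R$ if we choose $\Lambda$ large and then $\kappa$ small. On the relative boundary of $\mathcal R$ we have $\omega<0$ except where $v=v_1$. So, for small $\kappa$, the function $I_M-f$ is positive on that boundary, whereas it vanishes at $(v_0,\eps_0)$. It therefore has a nonpositive interior minimum, which contradicts Lemma~\ref{lem:super}.
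\end{proof}

\section{Isoperimetric regions in the sphere}
\label{sec:unique}

In this last section we identify all the minimizers in $\sph$. The case $\eps=0$ requires an approximation argument, since no regularity is known in advance.

\begin{theorem}
\label{th:main}
Let $n\geq1$ and $\eps\in[0,1]$. Given a measurable set $\Om\subset\sph^{2n+1}$ with $0<V(\Om)<1$, let $\la\in\rr$ be the number for which the balls $\be^\eps_\la(c)$ have volume $V(\Om)$. Then
\[
P_\eps(\Om)\geq P_\eps(\be^\eps_\la(c)).
\]
Equality holds if and only if $\Om$ coincides, up to a null set, with $\be^\eps_\la(c)$ for some $c\in\sph^{2n+1}$.
\end{theorem}

\begin{proof}
The inequality is Theorem~\ref{th:lg}. Suppose that equality holds.

If $\eps>0$, the proof of Lemma~\ref{lem:super} with $f=I$ shows that Proposition~\ref{prop:key} applies to $\Om$, with $\psi=0$ and $\cM=m[I]$. Since $\cN[I]=0$, it gives $\cD=0$. By Lemma~\ref{lem:center}, a component of $\Sg$ is then an open subset of some $\s^\eps_\la(c)$, with the same outer normal. This component is closed in the complement of the singular set, which is too small to disconnect $\s^\eps_\la(c)$. So its area is already $P_\eps(\Om)$, and there are no other components. Hence $1_\Om-1_{\be^\eps_\la(c)}$ is constant, and it vanishes because the volumes agree.

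From now on we deal with $P_0$. We write $I_0:=I(\cdot,0)$ and $\be(c):=\be^0_\la(c)$.

\smallskip
\emph{Step 1. Approximation.} For each $j$ choose a smooth function $\phi_j$ at $L^1$ distance at most $1/j$ from $1-2\cdot1_\Om$. Let $\psi_j:=\kappa_j\phi_j$, where $\kappa_j\in(0,1]$ is such that $\|\psi_j\|_{C^1}\leq1/j$. For any set $E$,
\[
\int_E\psi_j\,dv-\int_\Om\psi_j\,dv\geq\kappa_j\,\big(V(E\triangle\Om)-1/j\big).
\]
By (P3) there is $\eps_j\in(0,1/j)$ such that the minimum of $P_{\eps_j}(E)-I_0(V(E))+\int_E\psi_j\,dv$ is at most $\int_\Om\psi_j\,dv+\kappa_j/j$. A minimizer $E_j$ satisfies
\[
\big(P_{\eps_j}(E_j)-I_0(V(E_j))\big)+\kappa_j\,V(E_j\triangle\Om)\leq2\kappa_j/j.
\]
The first summand is nonnegative by Theorem~\ref{th:lg}. Thus $E_j\to\Om$ and $P_{\eps_j}(E_j)\to P_0(\Om)$.

We use the notation of Sections~\ref{sec:estimate} and \ref{sec:spheres} on the regular part $\Sg_j$ of $\partial E_j$, with $2n\la_j:=I_0'(V(E_j))\to2n\la$, and usually omit the index $j$. We have
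\[
-I_0''(V(E_j))=\frac{4n^2k_j^2}{(2n+1)\,I_0(V(E_j))},\qquad\cM\leq(2n+1)\,P_{\eps_j}(E_j).
\]
So the coefficient of $(\int F)^2$ in \eqref{eq:key} is at most $o(1)$. In view of \eqref{eq:intF},
\begin{equation}
\label{eq:small}
\cD\to0,\qquad\int F\leq C.
\end{equation}
Note that $F$, $\ell$ and $1+|\alpha|$ are uniformly comparable. On a set $\{|\alpha|\leq\Lambda\}$ with $\Lambda$ fixed, \eqref{eq:small} says that $|B|+\tau|BU|\to0$ in $L^2$. Since $|(BX)^\sharp|_g\leq|BX|+\tau|\ip{BU,X}|$, equations \eqref{eq:dv} and \eqref{eq:dc} give
\begin{equation}
\label{eq:local}
\int_{\{|\alpha|\leq\Lambda\}}|\nabla c|^2\to0,\qquad\int_{\{|\alpha|\leq\Lambda\}}|\nabla\vv|^2\leq C_\Lambda.
\end{equation}
Also, by \eqref{eq:grads},
\begin{equation}
\label{eq:dalpha}
|\nabla\alpha|\leq\tau|BU|+\ell^2,\qquad W(\alpha)=\tau\ip{BU,W}-\frac{\tau^2}R\,(1-s^2)\,\ell^2.
\end{equation}

\smallskip
\emph{Step 2. The limit measure.} By \eqref{eq:small}, the images of the area measures of $\Sg_j$ under $(p,\nu,\alpha)$ form a tight sequence. A subsequence converges to a measure $\mu_\infty$ of mass $P_0(\Om)$ on the space of normal pairs for $\eps=0$. For any smooth horizontal field $X$,
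\begin{equation}
\label{eq:gauss}
\int_\Om\divv_MX\,dv=\int g(X,\nu)\,d\mu_\infty.
\end{equation}
Let $\phi\in C^\infty(\sph)$ and $h\in C_c^\infty(\rr)$. We pass to the limit in $\int\divv\big(\phi(c)\,h(\alpha)\,W\big)=0$, using $\divv W=2n\alpha$, \eqref{eq:local} and \eqref{eq:dalpha}. The result is
\[
\int\phi(c)\,\big((k^2+\alpha^2)\,h'(\alpha)-2n\alpha\,h(\alpha)\big)\,d\mu_\infty=0.
\]
The factor containing $h$ equals $(k^2+\alpha^2)^{n+1}\big((k^2+\alpha^2)^{-n}h\big)'$. Therefore, the image of $\mu_\infty$ under $(c,\alpha)$ is a product
\begin{equation}
\label{eq:law}
\varpi\otimes\frac n\pi\,(k^2+\alpha^2)^{-n-1}\,d\alpha.
\end{equation}
Here $\varpi$ is a probability measure on $\sph$, by Proposition~\ref{prop:spheres} (ii) and the equality $P_0(\Om)=P_0(\be(c))$.

\smallskip
\emph{Step 3. A Poincar\'e inequality.} Let $\chi$ be a uniformly bounded sequence of admissible functions, and $\overline\chi$ their means with respect to $F\,d\mu$. The function $F(\chi-\overline\chi)$ has zero integral. By stability and \eqref{eq:product},
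\[
\int(\chi-\overline\chi)^2\,F\,LF\leq\int F^2|\nabla\chi|^2.
\]
From \eqref{eq:LF}, \eqref{eq:Fsize} and $|t|\leq2|B|$, we get
\[
F\,LF\geq(2n-C/j)\,F-C\,|B|\,(1+\beta^2s^2)^{-1/2}.
\]
The last term tends to zero in $L^1$ by \eqref{eq:small}. Hence
\begin{equation}
\label{eq:poincare}
2n\int F\,(\chi-\overline\chi)^2\leq\int F^2|\nabla\chi|^2+o(1).
\end{equation}

\smallskip
\emph{Step 4. The centers concentrate on a Hopf fiber.} Fix a Hermitian matrix $H$. The field $K(p):=iHp$ is Killing for all the metrics $g_\eps$. Define
\[
u:=\ip{K,N}=-\operatorname{Re}(iHp,\vv),\qquad\chi:=(Hc,c)=\frac{(H\vv,\vv)}{|\vv|^2},\qquad w:=u-\alpha\chi.
\]
Since $\vv=-i\alpha p+O(1)$, we have $u=\alpha\,(Hp,p)+O(1)$ and $\chi=(Hp,p)+O(1/\ell)$. So $w$ is uniformly bounded. By \eqref{eq:killing}, $Lu$ and $L\alpha$ tend to zero uniformly. By \eqref{eq:small}, $u$ and $\alpha$ are bounded in $L^1$.

We cannot put $\chi$ directly into \eqref{eq:poincare}, because \eqref{eq:local} gives no control for large $|\alpha|$. There we replace it with the quotient $u/\alpha$. Fix $\Lambda\geq1$ and a smooth cut-off $\zeta=\zeta(\alpha)$, with $\zeta=1$ for $|\alpha|\leq\Lambda$, $\zeta=0$ for $|\alpha|\geq2\Lambda$, and $|\zeta'|\leq2/\Lambda$. Let
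\[
\widetilde\chi:=\chi+(1-\zeta)\,w/\alpha,\qquad\text{so that}\quad\alpha\widetilde\chi=u-\zeta w,\quad|\widetilde\chi-\chi|\leq C/\Lambda.
\]
Using \eqref{eq:product} we obtain
\begin{align*}
\int\alpha^2|\nabla\widetilde\chi|^2&=Q(u-\zeta w)+o(1)=Q(\zeta w)+o(1)\\
&=\int w^2|\nabla\zeta|^2+Q(w,\zeta^2w)+o(1).
\end{align*}
With $\phi:=\zeta^2w$, we have
\[
Q(w,\phi)=Q(u,\phi)-Q(\alpha,\chi\phi)-\int\ip{\nabla\chi,\alpha\nabla\phi-\phi\nabla\alpha}.
\]
The first two terms tend to zero. So does the third: on $\{|\alpha|\leq2\Lambda\}$, by \eqref{eq:local} and \eqref{eq:dalpha}, $\nabla\chi\to0$ in $L^2$ while $\nabla\phi$ and $\nabla\alpha$ are bounded in $L^2$. On the other hand, \eqref{eq:dalpha} and \eqref{eq:law} give
\[
\limsup_{j\to\infty}\int w^2|\nabla\zeta|^2\leq C\Lambda^2\,\mu_\infty(\{|\alpha|\geq\Lambda\})\leq C/\Lambda,
\]
with $C$ independent of $\Lambda$. Now $F\leq C|\alpha|$ where $|\alpha|\geq1$, whereas $F\leq C$ and $\widetilde\chi=\chi$ elsewhere. Hence $\limsup\int F^2|\nabla\widetilde\chi|^2\leq C/\Lambda$. We apply \eqref{eq:poincare} to $\widetilde\chi$ and let $\Lambda\to\infty$, to conclude that $\int F(\chi-\overline\chi)^2\to0$.

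As $H$ is arbitrary, along a subsequence the matrices $cc^*$ concentrate at a single matrix, which must again be a projector of rank one. That is, there is $c_0\in\sph$ with
\begin{equation}
\label{eq:axis}
\int F\,|cc^*-c_0c_0^*|^2\to0.
\end{equation}
In particular, $\varpi$ is supported on the Hopf fiber through $c_0$.

\smallskip
\emph{Step 5. Conclusion.} Let $\Gamma\cong\mathrm U(n)$ be the stabilizer of $c_0$. If $Hc_0=0$, then $|u|\leq\ell\,|Hc|\leq CF\,|cc^*-c_0c_0^*|$, so $\int|u|\to0$ by \eqref{eq:axis} and \eqref{eq:small}. This means that the distributional derivative of $1_\Om$ along $K$ vanishes. Thus $\Om$ is $\Gamma$-invariant, and \eqref{eq:gauss} also holds for the average $\overline\mu$ of $\mu_\infty$ over $\Gamma$.

Let $\mu_c$ be the perimeter measure of $\be(c)$, lifted to its normal pairs. The measures $\overline\mu$ and $\int\mu_c\,d\varpi(c)$ are $\Gamma$-invariant, and both have the image \eqref{eq:law} under $(c,\alpha)$. Over the support of this image, the fibers of $(c,\alpha)$ are $\Gamma$-orbits by Proposition~\ref{prop:spheres} (i). So the two measures coincide, and
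\[
\int_\Om\divv_MX\,dv=\int\Big(\int_{\be(c)}\divv_MX\,dv\Big)\,d\varpi(c)
\]
for any horizontal field $X$. Since $\h$ is bracket generating, the function $1_\Om-\int1_{\be(c)}\,d\varpi(c)$ is constant. It vanishes because the volumes agree. Integrating over $\Om$ we get $V(\Om)=\int V(\Om\cap\be(c))\,d\varpi(c)$, and so $\Om=\be(c)$ for $\varpi$-almost every $c$.
\end{proof}

The case of half volume has an application to the Plateau problem. Write $p=(z_0,z')\in\cc\times\cc^n$. For a $C^1$ hypersurface $\Sg$ with $g$-unit normal $N$ and Riemannian area element $da$, let $A_h(\Sg):=\int_\Sg|N_h|\,da$ be its sub-Riemannian area.

\begin{corollary}
\label{cor:plateau}
Let $\Sg\subset\sph^{2n+1}$ be a compact embedded $C^1$ hypersurface, orientable or not, with boundary $\{z_0=0\}$. Then $A_h(\Sg)\geq a_n|\sph^{2n+1}|/2$. Equality holds if and only if $\Sg$ is one of the half-spheres $\{z_0\in e^{i\vartheta}[0,1]\}$, $\vartheta\in\rr$.
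\end{corollary}

\begin{proof}
The unitary map $\iota(z_0,z'):=(-z_0,z')$ fixes $\partial\Sg$. So $\Sg+\iota(\Sg)$ is a cycle modulo $2$, and it bounds a set $E$ with $\partial E\subseteq\Sg\cup\iota(\Sg)$ and $|\sph|\,P_0(E)\leq2A_h(\Sg)$. Take $p\notin\Sg\cup\iota(\Sg)$. The circle $\vartheta\mapsto(e^{i\vartheta}z_0,z')$ links $\partial\Sg$ once, so its half from $p$ to $\iota(p)$ has odd intersection number with the cycle. Hence $\iota$ exchanges $E$ with its complement, and $V(E)=1/2$. Theorem~\ref{th:main} gives the inequality.

If equality holds, then $E$ is a hemisphere $\be^0_0(c)$ with $\iota(c)=-c$. Its boundary $\s$ contains $\partial\Sg$, is $\iota$-invariant, and lies in $\Sg\cup\iota(\Sg)$. Thus $2A_h(\Sg)=A_h(\s)\leq2A_h(\Sg\cap\s)$, and so $N_h=0$ on the open subset $\Sg-\s$ of $\Sg$. By Stokes' theorem, no open piece of a $C^1$ hypersurface is tangent to a contact distribution. It follows that $\Sg\subseteq\s$, and $\Sg$ is one of the two halves of $\s$ bounded by $\partial\Sg$. Conversely, these halves have area $a_n|\sph|/2$.
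\end{proof}

\begin{remarks}
1. Some upper bound on $\eps$ is necessary. In the Berger $3$-spheres with sufficiently short fibers, the Clifford torus has less area than the minimal rotational sphere that encloses the same volume, see \cite{tu}.

2. Torralbo and Urbano also expect that, for $n=1$ and $0<\eps<1$, the spheres $\s^\eps_\la(c)$ are the only compact stable surfaces with constant mean curvature. Our argument uses global minimality and does not decide this.

3. The conjecture in \cite[Sect.~6]{hr2} concerns the three simply connected Sasakian models of dimension $3$. The flat one is covered by \cite{ckl1} and the positively curved one by Theorem~\ref{th:main}. The negatively curved model has infinite volume and is not treated here.
\end{remarks}

\end{document}
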